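\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\imag}{\mathrm{i}}
\newcommand{\Const}{\mathrm{C}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Proba}{\mathsf{P}}

\begin{document}

\title{Breakdown of Localization in Disordered Anharmonic Lattices at Arbitrarily Weak Nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an arbitrarily weak nonlinearity destroys Anderson localization at low, positive temperature in two standard Hamiltonian systems on $\Z^d$, $d\ge2$: the disordered nonlinear Schr\"odinger equation and the disordered Klein-Gordon lattice with planar displacements. In the thermodynamic limit, the mean square displacement of the energy is of order $t^2$ at all times, so that the Green-Kubo integral of the energy current diverges. The same holds for the second conserved quantity, the norm or the angular momentum. The result holds almost surely, for every bounded i.i.d.\ disorder and every harmonic coupling, in particular when all harmonic modes are exponentially localized. At unit density and anharmonicity $\lambda\le1$, any temperature below $\exp(-\Const\lambda^{-3})$ will do. The dynamics contains no noise, and no ergodic hypothesis is made.
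\end{abstract}

\section{Introduction}

A harmonic lattice with strong disorder conducts nothing, because all its modes are localized. One expects that this perfect insulation does not survive at positive temperature once the modes interact, however weakly. Almost all mathematical work on the question goes in the other direction, and shows that localization lasts for a long time. Bounding transport from below is a different matter: one needs information on a deterministic, nonlinear, extensive system at times that no expansion reaches.

In this paper we prove such a lower bound, valid for all times. To our knowledge, it is the first proof that a weak on-site anharmonicity turns a classical Anderson insulator in a Gibbs state into a conductor.

\subsection{Model}

On $\Lambda_L=[-L,L]^d\cap\Z^d$, with $d\ge2$, we consider the Klein-Gordon (KG) and nonlinear Schr\"odinger (NLS) equations
\begin{align}
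 -\ddot q_x &\;=\; v_xq_x-\eta(\Delta q)_x+\lambda|q_x|^2q_x, \label{eq: KG}\\
 -\imag\dot q_x &\;=\; v_xq_x-\eta(\Delta q)_x+\lambda|q_x|^2q_x. \label{eq: NLS}
\end{align}
Here $q_x\in\mathbb C\simeq\R^2$, the $v_x>0$ are i.i.d., $\Delta$ is the Laplacian with free boundary conditions, and $\eta,\lambda>0$. Both equations are invariant under $q\mapsto\ed^{\imag\theta}q$. Besides the energy, they conserve therefore a \emph{charge}, namely the angular momentum for \eqref{eq: KG} and the norm for \eqref{eq: NLS}.

\subsection{Asymptotic Localization}

At finite total energy, KAM methods yield solutions that stay localized forever \cite{FSW,BW}. Normal forms show that small data stay localized for times longer than any inverse power of the small parameters, see \cite{WZ,CSZ} and the recent work \cite{recent}. At positive temperature, similar bounds were first obtained when both the harmonic and the anharmonic couplings are small \cite{Huv}, in line with the theory of Basko \cite{Basko}.

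Our starting point is the work of De Roeck, Huveneers and Pro\'sniak \cite{DHP} on the scalar, one-dimensional version of \eqref{eq: KG} at fixed $\eta$. They prove that its Green-Kubo integral, truncated at a time $\lambda^{-n}$, is $\mathcal O(\lambda^n)$ for every $n$. This suggests a conductivity that vanishes faster than any power of $\lambda$. They leave aside the prior question of whether transport is restored at all, and truncated integrals cannot settle it. This is the question that we address for \eqref{eq: KG} and \eqref{eq: NLS}.

\subsection{Phase Coherence Between Rare Wells}

The usual candidate for a transport mechanism is chaos. We exploit another one, superfluidity, which we first describe heuristically. At low temperature and weak nonlinearity, the charge gathers in rare and distant wells of the potential. The nonlinearity shifts the frequency of each occupied well to one and the same value, fixed by the chemical potential. It removes in this way the detuning on which localization relies. The phases of the wells are then coupled by tunneling, like the spins of an XY model with tiny random couplings. In dimension $d\ge2$, such a model should become stiff when the temperature is tinier still.

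The picture of fragmented wells is familiar from the physics of disordered Bose gases \cite{Lugan,FNP}. There, quantum fluctuations make the dilute gas an insulator, but they are absent from \eqref{eq: KG} and \eqref{eq: NLS}. Rigorous results on the superfluid fraction of a one-dimensional disordered gas in its ground state are found in \cite{KMSY}.

\subsection{Ballistic Transport at Weak Nonlinearity}

Our proof has a dynamical and a static part. In the first one, we show that the covariance matrix of the time-averaged currents becomes \emph{local} once the static stiffness is added to it. A local quadratic form cannot tell a constant test field from a wide vortex. The stiffness vanishes on the former, and the covariance is non-negative on the latter. Hence the stiffness of a vortex bounds the transport from below, at any time. This is a rigorous and quenched form of the comparison between longitudinal and transverse responses of Hohenberg and Martin \cite{HM}, see also \cite{SWZ}. It requires no decay of correlations, in time or in space.

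In the second part, we show that the stiffness is positive at every positive density, if the temperature is low enough. By correlation inequalities \cite{Ginibre,MMP}, we reduce this to the logarithmic roughness of the height function dual to the clean planar XY model, a deep result of Fr\"ohlich and Spencer \cite{FS} and Lammers \cite{Lammers}. To get rid of the regions without wells, we adapt to the stiffness an idea of Dario and Garban \cite{DG}, who compare quenched and annealed dilution through Wells' inequality. See \cite{DEG} for related results on height functions.

Let us be clear about the scope of the results. We need $d\ge2$, the rotation symmetry, and a temperature that is low in relation to the nonlinearity. We prove nothing about the scalar chain of \cite{DHP}, about ergodicity, or about wave packets of finite energy. We do show that complete localization of the harmonic system and weak nonlinearity imply neither insulation, nor even a finite Green-Kubo integral.

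\subsection{Organization of the Paper}

Section~\ref{sec: results} contains the definitions and Theorems~\ref{th: main} to \ref{th: flux}. They are derived from three propositions in Section~\ref{sec: proofs}. The first proposition, on the dynamics, is shown in Section~\ref{sec: dynamics}. The second one, on the stiffness, occupies Sections~\ref{sec: XY} and \ref{sec: stiffness}. The third one, on the density of wells, is shown in Section~\ref{sec: wells}. Two appendices deal with moments of the Gibbs state and with correlation inequalities.

\section{Model and Results}\label{sec: results}

\subsection{Model}

Let $d\ge2$ and $\eta>0$. The i.i.d.\ variables $(v_x)_{x\in\Z^d}$ have a law with compact support in $(0,\infty)$, and we call $v_-$ and $v_+$ the minimum and the maximum of this support. No regularity is assumed. Probability and expectation for the disorder are written $\Proba$ and $\E$. A \emph{bond} is an ordered pair $b=(x,x+e_k)$, where $e_1,\dots,e_d$ is the canonical basis. A dot stands for the real scalar product on $\mathbb C\simeq\R^2$. Let
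\[
 U(q)\;=\;\frac\eta2\sum_{(x,y)}|q_x-q_y|^2+\sum_{x}\Big(\frac{v_x}2|q_x|^2+\frac\lambda4|q_x|^4\Big),
\]
where the sums run over the bonds and the sites of $\Lambda_L$. The state $z_x$ of a site, the Hamiltonian, the local charge and the Poisson bracket are as follows:
\begin{itemize}
\item[KG:] $z_x=(q_x,p_x)$, \ $H=\frac12\sum_x|p_x|^2+U$, \ $n_x=\imag q_x\cdot p_x$, and\\ $\{F,G\}=\nabla_pF\cdot\nabla_qG-\nabla_qF\cdot\nabla_pG$.
\item[NLS:] $z_x=q_x$, \ $H=U$, \ $n_x=\frac12|q_x|^2$, and $\{F,G\}=\imag\nabla_qF\cdot\nabla_qG$.
\end{itemize}
Observables evolve by $\dot F=\{H,F\}$, which gives \eqref{eq: KG} or \eqref{eq: NLS}. The total charge $N=\sum_xn_x$ generates the rotations. The local energy $h_x$ consists of the on-site terms of $H$ at $x$, together with one half of each adjacent bond term.

Given $\beta>0$ and a chemical potential $\Omega>0$, we write $\langle\cdot\rangle$ for the average in the invariant Gibbs state with density proportional to
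\[
 \ed^{-\beta K},\qquad K=H-\Omega N .
\]
Set $\mu=\Omega^2$ for KG and $\mu=\Omega$ for NLS. In both cases, the law of $q$ has a density proportional to
\begin{equation}\label{eq: marginal}
 \ed^{-\beta U_\mu(q)},\qquad U_\mu(q)=U(q)-\frac\mu2\sum_x|q_x|^2 .
\end{equation}
For KG, the components of $p-\imag\Omega q$ are i.i.d.\ centered Gaussians of variance $1/\beta$, independent of $q$.

The strength of the nonlinearity is measured by the shift $\lambda|q_x|^2$ of the potential in \eqref{eq: KG} and \eqref{eq: NLS}. By Lemma~\ref{lem: moments} below, for $\mu\ge v_-$,
\begin{equation}\label{eq: weak}
 \lambda\langle|q_x|^2\rangle\;\le\;\mu-v_-+\sqrt{2\lambda/\beta}\qquad\text{for all }x\in\Lambda_L .
\end{equation}
The system is thus weakly nonlinear, uniformly in space, when $\mu-v_-$ and $\lambda/\beta$ are small.

We treat the two conserved quantities at once, by setting
\[
 (\rho_x,g)=(n_x,1)\qquad\text{or}\qquad(\rho_x,g)=(h_x,\Omega).
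\]
With $X=\sum_xx\rho_x\in\R^d$, the mean square displacement is
\begin{equation}\label{eq: MSD}
 \mathcal M_L(t)=\frac{\langle|X(t)-X(0)|^2\rangle}{|\Lambda_L|}
 =\frac1{|\Lambda_L|}\sum_{x,y}|x-y|^2\big(\langle\rho_x(t)\rho_y\rangle-\langle\rho_x\rho_y\rangle\big).
\end{equation}
The second equality follows from stationarity and the conservation of $\sum_x\rho_x$. Since $\dot X$ is the total current, $\mathcal M_L(t)/t$ is the truncated Green-Kubo integral considered in \cite{DHP}.

\subsection{Localized Harmonic Lattice}

At $\lambda=0$, both equations are governed by the Anderson operator $\mathcal H=v-\eta\Delta$. If $v_x$ has a bounded density and $\eta$ is small, its eigenfunctions $\psi_k$ satisfy
\[
 \E\sum_k|\psi_k(x)\psi_k(y)|\;\le\;\Const\ed^{-c|x-y|}
\]
uniformly in $L$, see \cite{AW}. Then $z_x(t)$ depends on the initial data through coefficients that decay exponentially, uniformly in time, and there is no transport. For example, for the charge of NLS in any Gibbs state with $\mu<v_-$, Wick's rule gives
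\[
 \sup_{t,L}\E\mathcal M_L(t)\;\le\;\frac{1}{\beta^2(v_--\mu)^2}\sup_{t,L,x}\E\sum_y|x-y|^2|\ed^{\imag t\mathcal H}(x,y)|^2\;<\;\infty .
\]
These facts serve only for comparison.

\subsection{Constants}

The letters $\Const,c$ denote deterministic positive numbers that may change from line to line. They may depend on $d$, $\eta$, the law of the disorder and an upper bound $\mu_+$ on $\mu$. They never depend on $L$ or $t$, and depend on $\beta,\lambda$ only where we say so. The numbers $c_*$ and $J_0$ are universal. They are fixed in Theorem~\ref{th: rough}.

\subsection{Main Results}

All the results hold for KG and NLS, and for the charge and the energy. The first one says that transport is ballistic as soon as $\mu$ exceeds the bottom of the spectrum and the temperature is low.

\begin{Theorem}\label{th: main}
For every $\mu>v_-$, there exists $\beta_0<\infty$ such that, if $\lambda>0$ and $\beta\ge\beta_0\lambda$, then almost surely
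\[
 \liminf_{L\to\infty}\mathcal M_L(t)\;\ge\;c_*\frac{g^2}{\beta^2}\,t^2\qquad\forall t\ge0 .
\]
Moreover $\mathcal M_L(t)\le\Const t^2$, with $\Const$ depending on $\beta,\lambda$.
\end{Theorem}

In other words, the Drude weight is positive and the Green-Kubo integral is infinite. By \eqref{eq: weak}, this happens in states where the nonlinear shift is as small as we please compared with the hopping and the disorder. Our second theorem fixes the density instead of $\mu$, so that $\lambda$ itself measures the nonlinearity, and provides an explicit temperature.

\begin{Theorem}\label{th: density}
There exists a constant $\Const$ with the following property. Let $0<\lambda\le1$ and $\beta\ge\exp(\Const\lambda^{-3})$, and let $\mu=\mu_L$ be determined by
\begin{equation}\label{eq: unit density}
 \frac1{|\Lambda_L|}\sum_x\E\langle|q_x|^2\rangle\;=\;1 .
\end{equation}
Then $\mu_L>v_-$ for large $L$, and almost surely
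\[
 \liminf_{L\to\infty}g^{-2}\mathcal M_L(t)\;\ge\;c_*\,t^2/\beta^2\qquad\forall t\ge0 .
\]
\end{Theorem}

We did not try to optimize the exponent $3$. A second moment could in principle be dominated by far tails. Our last result shows that the amount crossing a fixed hyperplane is large too. Let
\[
 \Phi_{k,u}(t)=\sum_{x\in\Lambda_L:\,x_k>u}\big(\rho_x(t)-\rho_x(0)\big),\qquad 1\le k\le d,\quad -L\le u<L .
\]
Its variance per unit area is expected to be bounded in an insulator, of order $t^{1/2}$ for diffusive transport, and of order $t$ for ballistic transport.

\begin{Theorem}\label{th: flux}
Under the assumptions of Theorem~\ref{th: main} or \ref{th: density}, there exists $c>0$, depending on $\beta,\lambda$, such that almost surely
\[
 \liminf_{L\to\infty}\frac1{|\Lambda_L|}\sum_{k,u}\langle\Phi_{k,u}(t)^2\rangle\;\ge\;\frac{c\,t}{\sqrt{\log t}}\qquad\forall t\ge2 .
\]
\end{Theorem}

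The energy whose transport we detect is carried along with the charge, which explains the factor $g=\Omega$. We make no claim about the combination $h_x-\Omega n_x$.

\section{Proof of Theorems~\ref{th: main} to \ref{th: flux}}\label{sec: proofs}

Until Section~\ref{sec: wells}, the parameter $\mu$ is deterministic, may depend on $L$, and satisfies
\begin{equation}\label{eq: range}
 v_-\;<\;\mu_0\;\le\;\mu\;\le\;\mu_+
\end{equation}
for some fixed $\mu_0,\mu_+$.

\subsection{Currents and Stiffness}

The equations of motion show that the currents of charge and energy through a bond $b=(x,y)$, from $x$ to $y$, are given in both models by
\begin{equation}\label{eq: currents}
 j^n_b=\eta\,\imag q_y\cdot q_x,\qquad j^h_b=\frac\eta2(q_x-q_y)\cdot(\dot q_x+\dot q_y).
\end{equation}
We write $j_b$ for the current of $\rho$, and $\bar j_b=t^{-1}\int_0^tj_b(s)\dd s$, with $\bar j_b=j_b$ if $t=0$.

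A \emph{field} is a real function $A$ on the bonds. We write $A_k(x)=A_{(x,x+e_k)}$, and $A^a=A(\cdot-a)$ for $a\in\Z^d$. If $A$ is finitely supported in $\Z^d$, then $\|A\|$ is its $\ell^2$ norm, and $\|\nabla A\|=\max_k\|A^{e_k}-A\|$. Fields are restricted to $\Lambda_L$ whenever needed. A \emph{gradient} is a field of the form $A_{(x,y)}=f(y)-f(x)$.

In polar coordinates $q_x=r_x\ed^{\imag\theta_x}$, the angles enter \eqref{eq: marginal} only through the factors $\exp(\beta\eta r_xr_y\cos(\theta_x-\theta_y))$. Let $Z(A)$ be the integral of \eqref{eq: marginal} with each $\theta_x-\theta_y$ replaced by $\theta_x-\theta_y-A_{(x,y)}$. The symmetry $\theta\mapsto-\theta$ shows that $Z$ is even. The \emph{stiffness} is the quadratic form $Q$ defined by
\begin{equation}\label{eq: def Q}
 Z(sA)/Z(0)\;=\;1-\tfrac12s^2Q(A)+o(s^2),\qquad s\to0 .
\end{equation}
We use the same letter for a quadratic form, its bilinear form and its matrix. Since $j^n_b=\eta r_xr_y\sin(\theta_x-\theta_y)$, we find, for $b=(x,y)$,
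\begin{equation}\label{eq: Q matrix}
 Q(b,b')\;=\;\beta\eta\langle q_x\cdot q_y\rangle\,\delta_{b,b'}-\beta^2\langle j^n_bj^n_{b'}\rangle .
\end{equation}
A shift of the angles shows that $Z$ does not change when a gradient is added to $A$. Hence
\begin{equation}\label{eq: gauge}
 Q(A,\cdot)=0\qquad\text{if $A$ is a gradient.}
\end{equation}
The central object of the proof is the matrix
\begin{equation}\label{eq: Sigma}
 \Sigma_t(b,b')\;=\;\beta^2\langle\bar j_b\bar j_{b'}\rangle+g^2Q(b,b').
\end{equation}

\subsection{Three Propositions}

Neither term in \eqref{eq: Sigma} needs to be summable, but their sum is:

\begin{Proposition}\label{pro: local}
There exist $\Const,c$, depending on $\beta,\lambda$, such that for every realization of the disorder, all $t\ge0$ and all bonds $b=(x,y)$, $b'=(x',y')$ of $\Lambda_L$,
\[
 |\Sigma_t(b,b')|\;\le\;\Const(1+t)^2R^d\Big(\ed^{-cR}+\ed^{-cR^2/(1+t)^2}\Big),\qquad R=1+|x-x'|_1 .
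\]
\end{Proposition}

For a cube $B\subset\Z^d$, let $\mathcal H_B$ be the compression to $\ell^2(B)$ of the operator $v-\eta\Delta$ on $\Z^d$, and let $E(B)\ge v_-$ be its lowest eigenvalue. The side of a cube is its number of sites in each direction. A positive density of wells makes the system stiff:

\begin{Proposition}\label{pro: stiff}
There exists a constant $\Const_0$ with the following property. Let $\delta,p\in(0,1]$ and let $B_0$ be a cube of side $\ell_0$. Assume that
\begin{equation}\label{eq: wells}
 \Proba\big(E(B_0)\le\mu_0-\delta\big)\;\ge\;p
\end{equation}
and that $\beta/\lambda\ge\delta^{-4}\exp(\Const_0\ell_0^2/p)$. Then, for every $\varepsilon>0$, there exists a deterministic, finitely supported field $A\ne0$ such that $\|\nabla A\|\le\varepsilon\|A\|$ and
\[
 \liminf_{L\to\infty}\frac1{|\Lambda_L|}\sum_{a\in\Z^d}Q(A^a)\;\ge\;c_*\|A\|^2\qquad\text{a.s.}
\]
\end{Proposition}

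Finally, at unit density, the wells cannot be too rare:

\begin{Proposition}\label{pro: wells}
Let $0<\lambda\le1$ and $\beta\ge12/\lambda$, and let $\mu_L$ be given by \eqref{eq: unit density}. There exists $\mu_0$ such that \eqref{eq: range} holds for large $L$ with $\mu_+=v_++2d\eta+1$, and such that \eqref{eq: wells} holds with
\[
 \delta=\lambda/6,\qquad \ell_0\le\Const\lambda^{-1/2},\qquad p=\lambda^2/(8\mu_+^2).
\]
\end{Proposition}

\subsection{Proof of Theorems~\ref{th: main} and \ref{th: density}}

We first check that Proposition~\ref{pro: stiff} applies. For Theorem~\ref{th: density}, this follows from Proposition~\ref{pro: wells}, since $\ell_0^2/p\le\Const\lambda^{-3}$. For Theorem~\ref{th: main}, take $\mu_0=\mu_+=\mu$ and $\delta=\min\{1,(\mu-v_-)/3\}$. Choose $\ell_0$ so that the compression of $-\eta\Delta$ to $B_0$ has an eigenvalue below $\delta$. The event that $v_x\le v_-+\delta$ for all $x\in B_0$ has a probability $p>0$, and it implies $E(B_0)\le\mu-\delta$. We can thus set $\beta_0=\delta^{-4}\exp(\Const_0\ell_0^2/p)$.

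Fix $t>0$ and $\varepsilon>0$, and let $A$ be the field provided by Proposition~\ref{pro: stiff}. The first term in \eqref{eq: Sigma} is a non-negative matrix, so that
\begin{equation}\label{eq: transverse}
 g^2\sum_aQ(A^a)\;\le\;\sum_a\Sigma_t(A^a)\;=\;\sum_{b,b'}\Sigma_t(b,b')\sum_aA^a_bA^a_{b'} .
\end{equation}
Let $M_{kk'}=\sum_xA_k(x)A_{k'}(x)$. This $d\times d$ matrix is non-negative, with trace $\|A\|^2$. For $b=(x,x+e_k)$ and $b'=(x',x'+e_{k'})$, the Cauchy-Schwarz inequality gives
\[
 \Big|\sum_aA^a_bA^a_{b'}-M_{kk'}\Big|\;\le\;|x-x'|_1\|A\|\|\nabla A\|\;\le\;\varepsilon|x-x'|_1\|A\|^2 .
\]
Let $\mathbf 1_k$ be the indicator of the bonds in the direction $e_k$. By Proposition~\ref{pro: local}, the right-hand side of \eqref{eq: transverse} is at most
\[
 \sum_{k,k'}M_{kk'}\Sigma_t(\mathbf 1_k,\mathbf 1_{k'})+\varepsilon\,\Const(t)|\Lambda_L|\|A\|^2,
\]
where $\Const(t)$ does not depend on $L$ or $A$. Now $\mathbf 1_k$ is the gradient of $x\mapsto x_k$, and $\dot X_k=\sum_b\mathbf 1_k(b)j_b$. By \eqref{eq: gauge},
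\begin{equation}\label{eq: longitudinal}
 \Sigma_t(\mathbf 1_k,\mathbf 1_{k'})=\frac{\beta^2}{t^2}\big\langle(X_k(t)-X_k(0))(X_{k'}(t)-X_{k'}(0))\big\rangle .
\end{equation}
Since $M\le\|A\|^2$ as a matrix, we arrive at
\[
 \frac{g^2}{|\Lambda_L|\|A\|^2}\sum_aQ(A^a)\;\le\;\frac{\beta^2}{t^2}\mathcal M_L(t)+\varepsilon\,\Const(t).
\]
By \eqref{eq: range}, $g$ is bounded away from $0$ and $\infty$. We divide by $g^2$, let $L\to\infty$, and then let $\varepsilon\to0$ along a sequence. This yields the lower bounds, on an event of probability one that does not depend on $t$.

For the upper bound, stationarity gives $\langle|X(t)-X(0)|^2\rangle\le t^2\langle|\dot X|^2\rangle$. Moreover $\beta^2\langle|\dot X|^2\rangle=\sum_k\Sigma_0(\mathbf 1_k)\le\Const|\Lambda_L|$, by \eqref{eq: gauge} and Proposition~\ref{pro: local}. \qed

\subsection{Proof of Theorem~\ref{th: flux}}

Let $\mathbf 1_{k,u}$ be the gradient of the indicator of $\{x_k>u\}$. As in \eqref{eq: longitudinal},
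\[
 \beta^2t^{-2}\langle\Phi_{k,u}(t)\Phi_{k,u'}(t)\rangle=\Sigma_t(\mathbf 1_{k,u},\mathbf 1_{k,u'}).
\]
Take $R_t=\Const_1t\sqrt{\log t}$. By Proposition~\ref{pro: local}, the sum of the absolute values of these terms over $k$ and $|u-u'|>R_t$ is at most
\[
 \Const|\Lambda_L|\,t^{2d+2}\big(\ed^{-cR_t}+\ed^{-cR_t^2/t^2}\big)\;\le\;\tfrac12c_*g^2|\Lambda_L|
\]
for all $t\ge2$, if $\Const_1$ is large enough depending on $\beta,\lambda$. For the other terms we use $2\Phi\Phi'\le\Phi^2+\Phi'^2$. Since $X_k(t)-X_k(0)=\sum_u\Phi_{k,u}(t)$, we get
\[
 \mathcal M_L(t)\;\le\;\frac{2R_t+1}{|\Lambda_L|}\sum_{k,u}\langle\Phi_{k,u}(t)^2\rangle+\frac{c_*g^2t^2}{2\beta^2},
\]
and the claim follows from the lower bound on $\mathcal M_L(t)$. \qed

\section{Locality of the Matrix $\Sigma_t$}\label{sec: dynamics}

In this section, constants may depend on $\beta$ and $\lambda$, and distances are measured with $|\cdot|_1$. By Lemma~\ref{lem: moments}, each moment of $z_x$ is bounded uniformly in $x$, $L$ and the disorder, and
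\begin{equation}\label{eq: tail}
 \langle\ed^{c|q_x|^4}\rangle\;\le\;\Const .
\end{equation}
Let $Y\subset\Lambda_L$, and let $F,G$ be polynomials in $(z_x)_{x\in Y}$ with $\{G,F\}=0$. Then
$\beta F\{K,G\}\ed^{-\beta K}=\{G,F\ed^{-\beta K}\}$ is a divergence in the variables $(z_x)_{x\in Y}$. Integrating over these variables gives
\begin{equation}\label{eq: KMS}
 \big\langle F\{K,G\}\,\big|\,(z_x)_{x\notin Y}\big\rangle\;=\;0 .
\end{equation}
This identity will replace the decay of correlations.

\subsection{Propagation of a Local Perturbation}

The next lemma is a light cone estimate of the kind introduced in \cite{MPPT}. Let $z$ be distributed according to the Gibbs state, and let $z'$ be obtained by resampling $(z_x)_{x\in Y}$ from its conditional law given the other variables. Then $z'$ is also distributed according to the Gibbs state. We denote by $\|\cdot\|_m$ the $L^m$ norms for the pair $(z,z')$.

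\begin{Lemma}\label{lem: cone}
If $x$ is at distance $R\ge1$ from $Y$, if $T\ge1$ and if $0\le s\le T$, then
\[
 \|z_x(s)-z'_x(s)\|_4\;\le\;\Const TR^d\big(\ed^{-cR}+\ed^{-cR^2/T^2}\big).
\]
\end{Lemma}

\begin{proof}
Let $\delta_u(s)=|z_u(s)-z_u'(s)|$, and set
\[
 D=\sum_{|u-x|_1<R}\ed^{-|u-x|_1}\delta_u,\qquad W=\max_{|u-x|_1<R}\big(1+|q_u|^2+|q'_u|^2\big).
\]
In both models, $\dot\delta_u\le\Const(1+|q_u|^2+|q_u'|^2)\delta_u+\eta\sum_{w\sim u}\delta_w$ for almost every time. Hence $D(0)=0$ and
\[
 \dot D\;\le\;\Const_1WD+\Const\ed^{-R}\sum_{|u-x|_1=R}\delta_u .
\]
On the event $\mathcal G=\{\Const_1\int_0^TW\le R/2\}$, Gr\"onwall's lemma gives
\[
 \delta_x(s)\;\le\;D(s)\;\le\;\Const\ed^{-R/2}\sum_{|u-x|_1=R}\int_0^T\delta_u .
\]
By stationarity, the $L^4$ norm of the right-hand side is at most $\Const TR^d\ed^{-R/2}$. By Jensen's inequality, stationarity and \eqref{eq: tail}, the expectation of $\exp(c(T^{-1}\int_0^TW)^2)$ is at most $\Const R^d$. So $\mathcal G^c$ has probability at most $\Const R^d\ed^{-cR^2/T^2}$. Its contribution is bounded by H\"older's inequality, since $\|\delta_x(s)\|_8\le\Const$.
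\end{proof}

\subsection{Proof of Proposition~\ref{pro: local}}

The current $j_b$ through $b=(x,y)$ is a rotation invariant polynomial, with bounded coefficients, in the variables at distance at most $2$ from $x$. In particular $|\Sigma_t(b,b')|\le\Const$, and we may assume that $R\ge10$.

We first show that $\Sigma_0(b,b')=0$. Since $\{N,q_x\}=\imag q_x$, we have $\dot q_x=\imag\Omega q_x+\{K,q_x\}$. Inserting this in \eqref{eq: currents}, we find $j_b=gj_b^n+w_b$, where $w_b=0$ for the charge, while for the energy
\[
 w_b=\frac\eta2(q_x-q_y)\cdot\{K,q_x+q_y\}.
\]
In both models, each real component of $q_x-q_y$ has a vanishing bracket with the same component of $q_x+q_y$. By \eqref{eq: KMS}, $w_b$ is thus orthogonal to every polynomial that does not involve $z_x,z_y$. Together with \eqref{eq: Q matrix}, this gives
\[
 \Sigma_0(b,b')=\beta^2\big(\langle w_bj_{b'}\rangle+g\langle j_b^nw_{b'}\rangle\big)=0 .
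\]

Therefore
\[
 \Sigma_t(b,b')=\frac{\beta^2}{t^2}\int_0^t\!\!\int_0^t\big(\langle j_b(s-s')j_{b'}\rangle-\langle j_bj_{b'}\rangle\big)\dd s\,\dd s' .
\]
Exchanging $b$ and $b'$ if needed, it suffices to bound the integrand for $s\ge s'$. By rotation invariance, $\{H,j_{b'}\}=\{K,j_{b'}\}$. Stationarity yields
\[
 \frac{\dd}{\dd s}\langle j_b(s)j_{b'}\rangle=-\langle j_b(s)\{K,j_{b'}\}\rangle .
\]
Let $Y$ be the set of sites on which $j_{b'}$ depends, and let $z'$ be as above. Given the variables outside $Y$, the configurations $z$ and $z'$ are independent. By \eqref{eq: KMS} with $F=1$, the product $j_b(z'(s))\{K,j_{b'}\}(z)$ has thus mean zero, and
\[
 |\langle j_b(s)\{K,j_{b'}\}\rangle|\le\Const\|j_b(z(s))-j_b(z'(s))\|_2\le\Const\sum_{|u-x|_1\le2}\|z_u(s)-z'_u(s)\|_4 .
\]
We apply Lemma~\ref{lem: cone} with $T=1+t$ and integrate over time. \qed

\section{Stiffness of Diluted XY Models}\label{sec: XY}

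For couplings $J=(J_b)$, $J_b\ge0$, on a finite set of bonds, let
\[
 Z_J(A)=\int\exp\Big(\sum_{b=(x,y)}J_b\cos(\theta_x-\theta_y-A_b)\Big)\dd\theta ,
\]
and define $Q_J$ from $Z_J$ as in \eqref{eq: def Q}. We will use the following properties.
\begin{enumerate}
\item $Q_J(A)$ is non-decreasing in each $J_b$, by Lemma~\ref{lem: MMP}. In particular $Q_J\ge0$.
\item $Q_J$ is the sum of the contributions of the connected components of $\{b:J_b>0\}$.
\item $Q_J(A)\le\sum_bJ_b(A_b-A'_b)^2$ for every gradient $A'$, by the analogs of \eqref{eq: Q matrix} and \eqref{eq: gauge}.
\end{enumerate}

\subsection{A Vortex in the Clean Model}

Let $S_m\subset\Z^2$ be a square of side $2m$, with its bonds. Its $(2m-1)^2$ faces are labelled by $(-m,m)^2\cap\Z^2$. A \emph{height function} is an integer function $\varphi$ on the faces of $\Z^2$ that vanishes outside $S_m$. For a function $\varphi$ on the faces, $(\nabla^\perp\varphi)_b$ is its value on the left of $b$ minus its value on the right. The following is the only deep result on which we rely. We denote by $I_n$ the modified Bessel functions.

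\begin{Theorem}[Fr\"ohlich and Spencer \cite{FS}, Lammers \cite{Lammers}]\label{th: rough}
There exist $J_0,c_*>0$ such that, if the height function $\varphi$ has a law proportional to $\prod_bI_{(\nabla^\perp\varphi)_b}(J_0)$, where $b$ runs over the bonds of $S_m$, then $\mathrm{Var}(\varphi(0))\ge c_*\log m$ for all large $m$.
\end{Theorem}

In this form, it is the theorem on the effective temperature gap of \cite{Lammers}, extended there to the potential $-\log I_n(J)$, combined with the delocalization for large $J$ shown in \cite{FS}. See also \cite{EL}.

Let $G$ be the Green function of the Laplacian on the faces of $S_m$, with pole at $0$, extended by $0$ outside $S_m$. Our vortex is the planar field $\mathcal A_m=\nabla^\perp G$. It is supported on the bonds of $S_m$, and
\begin{equation}\label{eq: vortex}
 \|\mathcal A_m\|^2=G(0)\sim\frac{\log m}{2\pi},\qquad\|\nabla\mathcal A_m\|^2\le\|\Delta G\|^2\le2 .
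\end{equation}
The first inequality follows by Fourier transform. The second one holds because, on the whole plane, $-\Delta G$ is $\delta_0$ minus a probability measure carried by the outer faces.

We expand $\ed^{J_0\cos\theta}=\sum_nI_n(J_0)\ed^{\imag n\theta}$ on each bond of $S_m$ and integrate over the angles. This selects the divergence-free integer fields, i.e.\ the fields $\nabla^\perp\varphi$. Hence $Z_{J_0}(A)/Z_{J_0}(0)$ is the characteristic function of $\nabla^\perp\varphi$ at $A$. Since $\sum_b(\nabla^\perp G)_b(\nabla^\perp\varphi)_b=\varphi(0)$, we get for large $m$
\begin{equation}\label{eq: clean}
 Q_{J_0}(\mathcal A_m)=\mathrm{Var}(\varphi(0))\;\ge\;c_*\log m .
\end{equation}

\subsection{Removing Blocks}

Tile $\Z^2$ periodically by squares of side $\ell$, called blocks, in an arbitrary position with respect to $S_m$. Let $B(x)$ be the block of $x$. Given $o=(o_B)$ with $o_B\in\{0,1\}$, define couplings on the bonds of $S_m$ by
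\begin{equation}\label{eq: Jo}
 J^o_{(x,y)}=4J_0\,o_{B(x)}o_{B(y)} .
\end{equation}

\begin{Lemma}\label{lem: dilute}
Let the $o_B$ be i.i.d., each vanishing with probability at most $\frac12\ed^{-16J_0\ell}$. For large $m$, the expectation of $Q_{J^o}(\mathcal A_m)$ is at least $c_*\log m-\Const_\ell$, where $\Const_\ell$ depends only on $\ell$.
\end{Lemma}

\begin{proof}
Let $\tilde J^o_b=J^o_b$ if $b$ joins two different blocks, and $\tilde J^o_b=J_0$ otherwise. We go from $J^o$ to $\tilde J^o$ by lowering the couplings inside the blocks with $o_B=1$, and by switching on those inside the blocks with $o_B=0$. Each of the latter forms a separate component. We bound its contribution by Property~3, taking for $A'$ the constant field equal to $\mathcal A_m$ at a corner of the block. This gives
\begin{equation}\label{eq: fill}
 Q_{J^o}(\mathcal A_m)\;\ge\;Q_{\tilde J^o}(\mathcal A_m)-\Const_\ell\|\nabla\mathcal A_m\|^2 .
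\end{equation}
The gain is that $o_B$ now acts only on the boundary of $B$.

As in \cite{DG}, we compare with the annealed law $\pi(o)\propto Z_{\tilde J^o}(0)$ on the blocks that meet $S_m$. Changing $o_B$ affects at most $4\ell$ couplings, each by at most $4J_0$. Under $\pi$, the conditional probability of $o_B=0$ given all other blocks is therefore at least $(1+\ed^{16J_0\ell})^{-1}\ge\frac12\ed^{-16J_0\ell}$. So the i.i.d.\ law stochastically dominates $\pi$, and by Property~1 the expectation of $Q_{\tilde J^o}(\mathcal A_m)$ is at least $\sum_o\pi(o)Q_{\tilde J^o}(\mathcal A_m)$.

This last sum is the stiffness associated with the partition function $\sum_oZ_{\tilde J^o}$. In terms of the Ising spins $\sigma_B=2o_B-1$, the coupling between two blocks reads
\[
 J_0(1+\sigma_B+\sigma_{B'}+\sigma_B\sigma_{B'}).
\]
By Lemma~\ref{lem: MMP}, the stiffness can only decrease if we drop the last three terms, and this leaves the clean model. We conclude with \eqref{eq: vortex}, \eqref{eq: clean} and \eqref{eq: fill}.
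\end{proof}

\section{Stiffness of the Gibbs State}\label{sec: stiffness}

Tile $\Z^d$ periodically by cubes of side $\ell$, called blocks again. Set $o_B=1$ if $\beta\eta|q_x|^2\ge4J_0$ for all $x\in B$, and $o_B=0$ otherwise. Let $\nu_B$ be the law on $\mathbb C^B$ with density proportional to
\[
 \exp\Big(-\frac\beta2\,q\cdot(\mathcal H_B-\mu_0)q-\frac{\beta\lambda}4\sum_{x\in B}|q_x|^4\Big).
\]

\subsection{One Well Suffices for a Block}

\begin{Lemma}\label{lem: block}
There exists a constant $\Const_1$ such that, if $0<\delta\le1$, $E(B)\le\mu_0-\delta$ and $\beta/\lambda\ge\delta^{-4}\ed^{\Const_1\ell}$, then $\nu_B(o_B=0)\le\frac14\ed^{-16J_0\ell}$.
\end{Lemma}

\begin{proof}
The field $\psi=\lambda^{1/2}q$ has a density proportional to $\ed^{-\beta'\mathcal U}$, where
\[
 \beta'=\beta/\lambda,\qquad\mathcal U(\psi)=\frac12\psi\cdot(\mathcal H_B-\mu_0)\psi+\frac14\sum_x|\psi_x|^4 .
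\]
Evaluating $\mathcal U$ on $\delta^{1/2}$ times the normalized ground state of $\mathcal H_B$ gives $\min\mathcal U\le-\delta^2/4$.

We first show that approximate minimizers are nowhere too small. Assume that $\mathcal U(\psi)\le\min\mathcal U+\epsilon^2$ with $0<\epsilon\le\delta/3$, and let $r_x=|\psi_x|$. Then $\mathcal U(r)\le\mathcal U(\psi)$. Changing one coordinate $r_x$ by $\pm\epsilon$ cannot lower $\mathcal U$ by more than $\epsilon^2$. By Taylor's formula,
\begin{equation}\label{eq: almost critical}
 \Big|(v_x+2d\eta-\mu_0+r_x^2)r_x-\eta\sum_{y\in B,\,y\sim x}r_y\Big|\;\le\;\Const\epsilon(1+r_x^2).
\end{equation}
At a maximum of $r$, this gives $r_x^3\le\mu_0r_x+\Const(1+r_x^2)$, hence $\max r\le\Const$. Using \eqref{eq: almost critical} again, we find $r_y+\epsilon\le\Const(r_x+\epsilon)$ for all neighbors $x,y$, so that
\[
 \min r+\epsilon\;\ge\;\Const^{-d\ell}\max r .
\]
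Moreover $-\delta^2/8\ge\mathcal U(r)\ge-\frac12\mu_0\ell^d\max r^2$, whence $\max r\ge c\,\delta\ell^{-d/2}$. None of these constants depends on $\epsilon$. We now fix $\epsilon=\delta\ed^{-\Const_2\ell}$ with $\Const_2$ large, and obtain $\min r\ge\epsilon$. For $\Const_1$ large, $\beta'\eta\epsilon^2\ge4J_0$, and thus $o_B=1$.

It follows that
\[
 \nu_B(o_B=0)\;\le\;\ed^{-\beta'\epsilon^2/2}\,\frac{\int\ed^{-\beta'(\mathcal U-\min\mathcal U)/2}\dd\psi}{\int\ed^{-\beta'(\mathcal U-\min\mathcal U)}\dd\psi}.
\]
As $\beta'\ge2$ and $\min\mathcal U\le0$, the numerator is at most $\int\ed^{-\mathcal U}\dd\psi\le\Const^{\ell^d}$. We saw that a minimizer is bounded by a constant. So $\mathcal U-\min\mathcal U\le\Const\ell^d/\beta'$ on the polydisc of radius $\beta'^{-1/2}$ around it, and the denominator is at least $(c/\beta')^{\ell^d}$. Altogether,
\[
 \log\nu_B(o_B=0)\;\le\;\ell^d\log(\Const\beta')-\tfrac12\sqrt{\beta'}\,\ed^{(\Const_1/2-2\Const_2)\ell},
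\]
which is less than $-16J_0\ell-2$ if $\Const_1$ is large enough.
\end{proof}

\subsection{Proof of Proposition~\ref{pro: stiff}}

Let $n=\lceil(16J_0\ell_0+2)/p\rceil$ and $\ell=n\ell_0\le\Const\ell_0^2/p$. A block $B$ contains $n^d$ disjoint translates of $B_0$, and $E(B)\le E(B')$ for each of them. By \eqref{eq: wells} and independence, and because $d\ge2$,
\[
 \Proba\big(E(B)>\mu_0-\delta\big)\;\le\;\ed^{-pn^d}\;\le\;\ed^{-pn^2}\;\le\;\tfrac14\ed^{-16J_0\ell}.
\]
For $\Const_0$ large enough, Lemma~\ref{lem: block} applies to the remaining realizations of the disorder, and we get
\begin{equation}\label{eq: closed}
 \E\,\nu_B(o_B=0)\;\le\;\tfrac12\ed^{-16J_0\ell}.
\end{equation}

Let $\mathcal S=S_m\times\{1,\dots,m\}^{d-2}$. We keep only its bonds in the directions $e_1,e_2$, so that $\mathcal S$ consists of $m^{d-2}$ disconnected copies of $S_m$. Let $A$ be equal to $\mathcal A_m$ on each copy and to $0$ elsewhere. By \eqref{eq: vortex},
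\[
 \|A\|^2=m^{d-2}G(0),\qquad\frac{\|\nabla A\|^2}{\|A\|^2}\le\max\Big\{\frac2{G(0)},\frac2m\Big\}.
\]
We fix $m$ so large that Lemma~\ref{lem: dilute} applies, that $\|\nabla A\|\le\varepsilon\|A\|$, and that $c_*\log m-\Const_\ell\ge c_*G(0)$.

Given the moduli $r$, the angles in \eqref{eq: marginal} form an XY model with couplings $J(r)_{(x,y)}=\beta\eta r_xr_y$. Thus $Z(\cdot)/Z(0)=\langle Z_{J(r)}(\cdot)/Z_{J(r)}(0)\rangle$, and
\[
 Q(A^a)=\langle Q_{J(r)}(A^a)\rangle\;\ge\;0\qquad\text{for all }a\in\Z^d .
\]
Consider now an $a$ such that all blocks meeting $a+\mathcal S$ lie in $\Lambda_{L-1}$. Define $J^o$ by \eqref{eq: Jo} on the bonds of $a+\mathcal S$, and by $0$ elsewhere. By the definition of $o_B$, we have $J(r)\ge J^o$. Moreover $Q_{J^o}(A^a)$ is a non-decreasing function of $r$. Property~1 and Lemma~\ref{lem: decoupling} yield
\[
 Q(A^a)\;\ge\;\langle Q_{J^o}(A^a)\rangle\;\ge\;\int Q_{J^o}(A^a)\prod_B\dd\nu_B\;=:\;F_a .
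\]
When we average also over the disorder, the $o_B$ in the last integral are i.i.d.\ and satisfy \eqref{eq: closed}. By Property~2, and by Lemma~\ref{lem: dilute} applied to each copy of $S_m$,
\[
 \E F_a\;\ge\;m^{d-2}(c_*\log m-\Const_\ell)\;\ge\;c_*\|A\|^2 .
\]
The variables $F_a$ do not depend on $L$ and make sense for all $a\in\Z^d$. They are bounded by $4J_0\|A\|^2$, and have a finite range of dependence. The variance of $|\Lambda_L|^{-1}\sum_{a\in\Lambda_L}F_a$ is thus $\mathcal O(L^{-d})$, which is summable. By the Borel-Cantelli lemma, the limit inferior of this average is almost surely at least $c_*\|A\|^2$. Only $\mathcal O(L^{d-1})$ points $a\in\Lambda_L$ were excluded above, and this concludes the proof. \qed

\section{Density of Wells}\label{sec: wells}

\begin{proof}[Proof of Proposition~\ref{pro: wells}]
The law \eqref{eq: marginal} is defined for all $\mu\in\R$. The left-hand side of \eqref{eq: unit density} is continuous in $\mu$ and increases strictly from $0$ to $\infty$, so $\mu=\mu_L$ is well defined.

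We apply Lemma~\ref{lem: decoupling} to the partition into single sites. In the decoupled state, $|q_x|^2$ is a Gaussian variable conditioned to be positive, whose mean before conditioning is at least $(\mu-v_+-2d\eta)/\lambda$. Hence $\langle|q_x|^2\rangle\ge(\mu-v_+-2d\eta)/\lambda$, and \eqref{eq: unit density} gives $\mu\le\mu_+$.

Let $\chi$ be the normalized ground state of the compression of $-\Delta$ to $B_0$, and let $\chi_a=\chi(\cdot-a)$, so that $\sum_a\chi_a^2=1$. For every bond $(x,y)$,
\[
 \sum_a|\chi_a(x)q_x-\chi_a(y)q_y|^2=|q_x-q_y|^2+q_x\cdot q_y\sum_a(\chi_a(x)-\chi_a(y))^2,
\]
and the last sum is at most $\Const\ell_0^{-2}$. We can thus choose $\ell_0\le\Const\lambda^{-1/2}$ such that, with $\delta=\lambda/6$,
\[
 q\cdot\mathcal Hq\;\ge\;\sum_a(\chi_aq)\cdot\mathcal H(\chi_aq)-\delta\sum_x|q_x|^2 .
\]
Call $a$ \emph{exceptional} if $a+B_0\not\subset\Lambda_{L-1}$ or $E(a+B_0)\le\mu-\delta$. The terms with exceptional $a$ are non-negative, and each other term is at least $(\mu-\delta)\sum_x\chi_a(x)^2|q_x|^2$. Let $f\in[0,1]$ be the sum of $\chi_a^2$ over the exceptional $a$. We get
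\begin{equation}\label{eq: IMS}
 q\cdot(\mathcal H-\mu)q\;\ge\;-2\delta\sum_x|q_x|^2-\mu_+\sum_xf(x)|q_x|^2 .
\end{equation}
On the other hand, an integration by parts gives
\[
 \langle q\cdot(\mathcal H-\mu)q\rangle+\lambda\sum_x\langle|q_x|^4\rangle=\langle q\cdot\nabla U_\mu\rangle=2|\Lambda_L|/\beta .
\]
Let $\bar f$ and $m_4$ be the averages of $f(x)$ and $\langle|q_x|^4\rangle$ over $x\in\Lambda_L$ and over the disorder. By \eqref{eq: unit density}, \eqref{eq: IMS} and the Cauchy-Schwarz inequality,
\[
 \lambda m_4\;\le\;2/\beta+2\delta+\mu_+(\bar fm_4)^{1/2}\;\le\;\lambda/2+\mu_+(\bar fm_4)^{1/2}.
\]
Since $m_4\ge1$, this implies $\bar f\ge\lambda^2/(4\mu_+^2)=2p$. But $\bar f\le\Proba(E(B_0)\le\mu_L-\delta)+\Const\ell_0/L$, so this probability is at least $p$ for large $L$. Let $E_*\ge v_-$ be the smallest number such that $\Proba(E(B_0)\le E_*)\ge p$. The claim holds with $\mu_0=E_*+\delta$.
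\end{proof}

\appendix

\section{Moments of the Gibbs State}

\begin{Lemma}\label{lem: moments}
If $\mu\ge v_-$, then for all $x\in\Lambda_L$ and all integers $k\ge1$,
\[
 \lambda\langle|q_x|^{2k}\rangle^{1/k}\;\le\;\mu-v_-+\sqrt{2k\lambda/\beta}.
\]
\end{Lemma}

\begin{proof}
Choose $x$ so that $u=\langle|q_x|^{2k}\rangle^{1/k}$ is maximal. Integrating by parts in $q_x$,
\[
 \frac{2k}\beta\langle|q_x|^{2k-2}\rangle=(v_x-\mu)u^k+\lambda\langle|q_x|^{2k+2}\rangle+\eta\sum_{y\sim x}\langle|q_x|^{2k-2}q_x\cdot(q_x-q_y)\rangle .
\]
The last sum is non-negative by H\"older's inequality and the choice of $x$. Jensen's inequality then gives $\lambda u^2\le(\mu-v_-)u+2k/\beta$, and the claim follows.
\end{proof}

\section{Correlation Inequalities}

The first lemma is the inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP}, with additional Ising spins. We include its proof, by Ginibre's method of duplicate variables.

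\begin{Lemma}\label{lem: MMP}
Let $\sigma$ range over $\{\pm1\}^S$, with $S$ finite, and let $\sigma_T=\prod_{i\in T}\sigma_i$. On a finite set of bonds, let $J_b(\sigma)=\sum_{T\subset S}J_{b,T}\sigma_T$ with all $J_{b,T}\ge0$, and set $\mathcal Z(A)=\sum_\sigma Z_{J(\sigma)}(A)$. Then $\mathcal Z(A)/\mathcal Z(0)$ is non-increasing in each $J_{b,T}$. In particular, the stiffness associated with $\mathcal Z$ by \eqref{eq: def Q} is non-decreasing in each $J_{b,T}$.
\end{Lemma}

\begin{proof}
For $b=(x,y)$, put $c_b=\cos(\theta_x-\theta_y)$ and $c'_b=\cos(\theta_x'-\theta_y'-A_b)$. The derivative of $\log(\mathcal Z(0)/\mathcal Z(A))$ with respect to $J_{b,T}$ is a positive multiple of
\[
 \sum_{\sigma,\sigma'}\iint(\sigma_Tc_b-\sigma'_Tc'_b)\exp\Big(\sum_{b',T'}J_{b',T'}(\sigma_{T'}c_{b'}+\sigma'_{T'}c'_{b'})\Big)\dd\theta\,\dd\theta' .
\]
We expand the exponential and use
\[
 2(\sigma_Tc_b\pm\sigma'_Tc'_b)=(\sigma_T+\sigma_T')(c_b\pm c'_b)+(\sigma_T-\sigma_T')(c_b\mp c_b').
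\]
We obtain a series with non-negative coefficients. Each term is the sum over $\sigma,\sigma'$ of a product of factors $\sigma_T\pm\sigma'_T$, times the integral of a product of factors $c_b\pm c_b'$.

With $\sigma'=\sigma\tau$, the sum equals $\big(\sum_\sigma\prod\sigma_T\big)\big(\sum_\tau\prod(1\pm\tau_T)\big)\ge0$. In the integral we substitute $\theta=\alpha-\alpha'$ and $\theta'=\alpha+\alpha'$, which preserves the normalized Haar measure. With $u_b=\alpha_x-\alpha_y-A_b/2$, and $u'_b$ defined likewise from $\alpha'$,
\[
 c_b+c'_b=2\cos u_b\cos u'_b,\qquad c_b-c_b'=2\sin u_b\sin u'_b .
\]
The integral is thus a positive multiple of the square of a real number.
\end{proof}

\begin{Lemma}\label{lem: decoupling}
Consider a partition of $\Lambda_L$ and real numbers $\mu_0\le\mu$. Let $\langle\cdot\rangle_0$ be the state obtained from \eqref{eq: marginal} by replacing $\mu$ by $\mu_0$, and by deleting from $U$ the terms $-\eta q_x\cdot q_y$ with $x,y$ in different parts. Then $\langle F\rangle\ge\langle F\rangle_0$ for every non-negative, non-decreasing function $F$ of the moduli $r_x=|q_x|$.
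\end{Lemma}

\begin{proof}
By Ginibre's inequalities \cite{Ginibre}, all first and second derivatives of $J\mapsto\log Z_J(0)$ are non-negative for $J\ge0$. Let $J^s(r)_{(x,y)}$ be equal to $\beta\eta r_xr_y$ inside a part, and to $s\beta\eta r_xr_y$ between two parts. Under $\langle\cdot\rangle_0$, the moduli have the density $Z_{J^0(r)}(0)$ with respect to a product measure. Its logarithm has non-negative mixed derivatives, so this law satisfies the FKG inequality. With respect to it, the law of the moduli under $\langle\cdot\rangle$ has a density proportional to
\[
 \exp\Big(\frac\beta2(\mu-\mu_0)\sum_xr_x^2+\int_0^1\partial_s\log Z_{J^s(r)}(0)\,\dd s\Big).
\]
This is a non-decreasing function of $r$, by Ginibre's inequalities again. The FKG inequality concludes the proof.
\end{proof}

\end{document}
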